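\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norms}[1]{\Vert #1\Vert}
\newcommand{\iprods}[1]{\langle #1\rangle}

\title{Fastest Mixing Markov Chains in Almost-Linear Time\\ via Smoothed Gap Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

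\begin{abstract}
Given a connected graph with $m$ edges and a distribution $\pi$ on its vertices, the fastest mixing problem asks for the $\pi$-reversible Markov chain on the graph with the largest spectral gap.
We give a randomized algorithm that solves this semidefinite program to relative accuracy $\eps$ in time $m^{1+o(1)}(\eps^{-1}\log(1/\pi_{\min}))^{O(1)}$.
Unlike the bounds for earlier first-order methods, this one does not depend on the optimal gap, which can be of order $n^{-2}$ on an $n$-vertex graph.
The same result holds for maximizing a generalized algebraic connectivity and for minimizing total effective resistance, under simultaneous degree, capacity, and cost constraints.
The main tool is a smoothing homotopy in the spirit of the accelerated smoothed gap reduction algorithm (ASGARD).
It reduces the matrix problem to a short sequence of problems with a few random demand vectors, and we solve those by minimum-cost flows.
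\end{abstract}

\section{Introduction}\label{sec:intro}
Let $G=(V,E)$ be a connected graph with $n$ vertices and $m$ edges.
For weights $w\in\R^m_+$, let $L(w):=\sum_{e\in E}w_ea_ea_e^{\top}$ be the Laplacian, where $a_e\in\R^n$ is the signed incidence vector of $e$.
We study the spectral design problem
\begin{equation}\label{eq:main}
\lambda^{\star}:=\max_{w\in\Wc}\Big\{\lambda(w):=\max\{\lambda : L(w)\succeq\lambda CC^{\top}\}\Big\},
\end{equation}
where $C$ is a given matrix with $C^{\top}\one=0$, and
\begin{equation}\label{eq:polytope}
\Wc:=\Big\{w\in\R^m_+ :\ \sum_{e\ni v}w_e\le b_v\ (v\in V),\quad w_e\le u_e\ (e\in E),\quad \ell^{\top}w\le1\Big\}.
\end{equation}
The three families of constraints limit the weighted degrees, the individual weights, and the total cost.

With $b=\pi$ and $CC^{\top}=\mathrm{Diag}(\pi)-\pi\pi^{\top}$, problem \eqref{eq:main} is the spectral gap form of the \emph{fastest mixing Markov chain} problem of Boyd, Diaconis, and Xiao \cite{BDX04}.
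Its value is also called the reweighted second eigenvalue, and it controls vertex expansion through Cheeger-type inequalities \cite{KLT22,OZ22}.
With the cost constraint alone, \eqref{eq:main} gives Fiedler's absolute algebraic connectivity \cite{Fie90} and the fastest mixing Markov process \cite{SBXD06}.
Relaxations that combine these constraints are used in network design \cite{LZ20}.

\medskip
\noindent\textit{\textbf{Motivation.}}
For fixed weights, $\lambda(w)$ can be approximated in nearly linear time with a Laplacian solver \cite{ST14}.
Optimizing the weights has been much more expensive.
Interior-point methods such as \cite{JKLPS20} manipulate dense matrices.
The matrix multiplicative weights method \cite{AK16}, applied to reweighted eigenvalues by Lau, Tung, and Wang \cite{LTW24}, has almost-linear cost per iteration, but its iteration count grows like $1/\lambda^{\star}$.
For uniform $\pi$, this factor is of order $n$ on a planar grid and $n^2$ on a path.
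The almost-linear time partitioning algorithms of \cite{LTW24} find sparse cuts without solving \eqref{eq:main} to relative accuracy $\eps$.

Width-independent solvers such as \cite{ALO16} remove a similar factor when the matrix inequality is of packing type, whereas the one in \eqref{eq:main} is of covering type.
A width-independent method for mixed packing and covering programs was announced in \cite{JLLPT20}, but its authors later reported an error in the analysis.
To our knowledge, the following question has remained open:
\begin{itemize}
\item[] ``\textit{Can the fastest mixing chain be approximated to relative accuracy $\eps$ in almost-linear time, however small its spectral gap is?}''
\end{itemize}

\noindent\textit{\textbf{Contribution.}}
We show that it can.
If the entries of $b$, $u$, and $\ell$ lie in $[1/U,U]$, our algorithms run in time $m^{1+o(1)}(\eps^{-1}\log U)^{O(1)}$ and cover three cases:
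\begin{itemize}
\item[] Case 1: Minimizing $\tr(Q^{\top}L(\rho+w)^{\dagger}Q)$ for given $Q$ and base weights $\rho$ (Theorem~\ref{th:trace}).
\item[] Case 2: Problem \eqref{eq:main}, and the total effective resistance problem of \cite{GBS08} (Theorem~\ref{th:spectral}).
\item[] Case 3: The fastest mixing Markov chain (Theorem~\ref{th:fmmc}).
\end{itemize}
Case 1 is the core.
A trace can be estimated from a few Gaussian vectors, and the resulting sampled problem is a flow problem with few commodities.
However, the estimate is reliable only at weights chosen \emph{before} sampling, so it gives no guarantee for the minimizer of the sampled problem.

We resolve this with the central idea of ASGARD \cite{TD21,TFC18}.
There, the smoothing parameter in Nesterov's technique \cite{Nes05} is driven to zero during the run.
The current smoothed objective serves as a Lyapunov function, and a quadratic term left by each step pays for the next decrease of the parameter.
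This yields a guarantee on the last iterate for the original objective.
In our setting, one sampled step is good only for the Moreau envelope of the true objective, but it remains good after the smoothing parameter is halved.
After logarithmically many halvings, the envelope and the objective essentially agree.

Several other ingredients have precedents.
Geometrically increasing proximal penalties appear in stochastic optimization in \cite{AZ18,DDXZ21,FKT20}.
The closest of these is \cite{DDXZ21}, which uses them to turn distance bounds into objective bounds.
Our step needs only polylogarithmically many samples for fixed $\eps$ because the sampling error of the gradient is small \emph{relative to each coordinate}, a property familiar from resistance sketches \cite{SS11}.
To solve the sampled problems, we use dual averaging \cite{Xiao10}, the packing framework of \cite{PST95}, and almost-linear time minimum-cost flow \cite{BCKLPPSS23,CKLPPS22}.
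Reductions from other multi-commodity problems to single-commodity convex flows appear in \cite{CGS25}.

\medskip
\noindent\textit{\textbf{Paper outline.}}
Section~\ref{sec:prelim} fixes the assumptions, lists the external results we use, and introduces the smoothed objective.
Section~\ref{sec:alg} develops the algorithms and proves the three theorems.
Section~\ref{sec:concl} discusses limitations.
The flow computations are in the appendices.

\section{Basic Concepts, Assumptions, and Smoothing}\label{sec:prelim}
For vectors, $\norms{\cdot}$ is the Euclidean norm, and inequalities are entrywise.
For matrices, $\norms{\cdot}$ is the spectral norm, $\norms{\cdot}_p$ is the Schatten $p$-norm, and $\dagger$ denotes the pseudoinverse.
For $z>0$ and $g\perp\one$, the Dirichlet and Thomson principles state that
\begin{equation}\label{eq:thomson}
g^{\top}L(z)^{\dagger}g=\max_{v\in\R^n}\big\{2g^{\top}v-v^{\top}L(z)v\big\}
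=\min_{f\in\R^m}\Big\{\sum_e\frac{f_e^2}{z_e} : \sum_ef_ea_e=g\Big\}.
\end{equation}
The minimizer on the right is the \emph{electrical flow} of $g$ for the weights $z$.
By the first equality, $z\mapsto L(z)^{\dagger}$ is convex and nonincreasing in the Loewner order.
It is also homogeneous of degree $-1$.

\subsection{Basic assumptions and external results}
\begin{assumption}\label{as:A1}
The data of \eqref{eq:main} satisfy the following conditions.
\begin{itemize}
\item[$\mathrm{(a)}$] $G$ is connected, has $n\ge2$ vertices, and has no loops.
\item[$\mathrm{(b)}$] All entries of $b$, $u$, and $\ell$ lie in $[1/U,U]$, where $U\ge2$.
\item[$\mathrm{(c)}$] $C\neq0$, $C^{\top}\one=0$, and a product of $C$ or $C^{\top}$ with a vector costs $O(m)$ operations.
\end{itemize}
\end{assumption}

Fix $\eps\in(0,1/30]$, and put $N:=mU/\eps$ and $\Lambda:=\eps^{-1}\log N$.
A positive number is \emph{moderate} if it lies between $N^{-O(1)}$ and $N^{O(1)}$.
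We count operations on real numbers, including elementary functions, rounding, and Gaussian sampling.
\emph{Almost-linear time} means $m^{1+o(1)}\Lambda^{O(1)}$ operations, which is $m^{1+o(1)}(\eps^{-1}\log U)^{O(1)}$.
\emph{With high probability} means with probability at least $1-N^{-a}$ for any prescribed constant $a$.
The notation $\alpha\Wc$ refers to the scaled polytope, which again has the form \eqref{eq:polytope}.

We use three published algorithms.
\begin{itemize}
\item[(F1)] A minimum-cost flow in a digraph with $m'$ arcs, whose demands, capacities, and costs are integers of magnitude at most $U'$, can be computed exactly in time $m'^{\,1+o(1)}\log^2U'$ \cite{CKLPPS22}. This can be done deterministically \cite{BCKLPPSS23}.
\item[(F2)] Single-source distances in such a digraph, with possibly negative arc lengths but no negative cycle, can be computed by a Las Vegas algorithm in expected time $m'\log^{O(1)}(m'U')$ \cite{BNW22}.
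\item[(F3)] For moderate weights $z$ and moderate $\delta<1$, one can construct with high probability a symmetric linear operator $Z$ with $L(z)^{\dagger}\preceq Z\preceq(1+\delta)L(z)^{\dagger}$. Constructing $Z$, and applying it to a vector, each take time $m\log^{O(1)}N$ \cite{KS16,ST14}.
\end{itemize}
Each algorithm below makes $\Lambda^{O(1)}$ calls to these routines, so a union bound covers their failure probabilities.

\subsection{Smoothing technique for the trace criterion}
Given $\rho>0$ and a matrix $Q$ with $Q^{\top}\one=0$, define
\begin{equation}\label{eq:phi}
\phi(w):=\tr\big(Q^{\top}L(\rho+w)^{\dagger}Q\big),\qquad w\in\R^m_+.
\end{equation}
For a compact convex set $\Xc\subset\R^m_+$ and a smoothing parameter $\beta>0$, let
\begin{equation}\label{eq:envelope}
\phi_{\beta}(x;\Xc):=\min_{w\in\Xc}\Big\{\phi(w)+\tfrac{1}{2\beta}\norms{w-x}^2\Big\}.
\end{equation}
This is the Moreau envelope of $\phi$ restricted to $\Xc$.
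Equivalently, it is the Nesterov smoothing of that function with a quadratic prox-function.
Write $\rho_{\min}:=\min_e\rho_e$.

\begin{lemma}\label{le:basic}
Suppose that $\phi(0)\le1$. For all $w,x\in\R^m_+$, the following statements hold.
\begin{itemize}
\item[$\mathrm{(a)}$] $\phi$ is convex, $0\le\phi(w)\le1$, and $\phi(\alpha w)\le\phi(w)/\alpha$ for $\alpha\in(0,1]$.
\item[$\mathrm{(b)}$] The vector $s(w):=-\nabla\phi(w)$ has entries $s_e(w)=\norms{Q^{\top}L(\rho+w)^{\dagger}a_e}^2$, and $\iprods{s(w),\rho+w}\le1$.
\item[$\mathrm{(c)}$] $\phi(x)\le\phi_{\beta}(x;\Xc)+\beta/(2\rho_{\min}^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:thomson} and $\rho+\alpha w\ge\alpha(\rho+w)$.
Differentiating the inverse of $L(\rho+w)$ on $\one^{\perp}$ gives the formula for $s_e$.
With $L:=L(\rho+w)$, we then have $\iprods{s(w),\rho+w}=\tr(Q^{\top}L^{\dagger}LL^{\dagger}Q)=\phi(w)\le1$.
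In particular, $\norms{s(x)}\le\norms{s(x)}_1\le1/\rho_{\min}$, so $\phi(w)\ge\phi(x)-\norms{w-x}/\rho_{\min}$.
Inserting this bound into \eqref{eq:envelope} and minimizing over $\norms{w-x}$ proves (c).
\end{proof}

\section{The Algorithms and Their Guarantees}\label{sec:alg}
We first analyze one sampled step.
We then iterate it with a decreasing smoothing parameter and treat the three cases in turn.

\subsection{The sampled step and one-iteration analysis}
Draw independent standard Gaussian vectors $\xi_1,\dots,\xi_r$, put $g_i:=Q\xi_i/\sqrt r$, and define
\begin{equation}\label{eq:sampled}
\hat\phi(w):=\sum_{i=1}^rg_i^{\top}L(\rho+w)^{\dagger}g_i,\qquad
\hat F(w):=\hat\phi(w)+\tfrac{1}{2\beta}\norms{w-x}^2.
\end{equation}
Given a center $x$ and a tolerance $\theta$, the sampled step finds
\begin{equation}\label{eq:step}
x^{+}\in\Xc\quad\text{such that}\quad\hat F(x^{+})\le\min_{w\in\Xc}\hat F(w)+\theta.
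\end{equation}
The next lemma shows that this step is cheap.
It holds for arbitrary vectors $g_i\perp\one$, and its proof is in Appendix~\ref{apdx:step}.

\begin{lemma}\label{le:step}
Let $\Xc=\alpha\Wc$ with $\alpha\in[1/4,1]$.
Let $\theta\in(0,1/2]$ and $r,1/\theta\le\Lambda^{O(1)}$, and let $\beta$ and the entries of $\rho$ be moderate.
If $\rho\in\Xc$, $x\in(1-\theta)\Xc$, and $\hat\phi(0)\le2$, then a point $x^{+}$ satisfying \eqref{eq:step} can be computed in almost-linear time with high probability.
\end{lemma}

We cannot compare $\phi(x^+)$ with $\hat\phi(x^+)$, since $x^+$ depends on the samples.
The following key estimate avoids this comparison.

\begin{lemma}\label{le:key}
Let $\Xc\subset\R^m_+$ be compact and convex, $x\in\Xc$, $\phi(0)\le1$, and $\theta\in(0,1/2]$.
With probability at least $1-2(m+1)e^{-r\theta^2/8}$, we have $\hat\phi(0)\le2$, and every $x^{+}$ satisfying \eqref{eq:step} obeys
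\begin{equation}\label{eq:key}
\phi_{\beta/2}(x^{+};\Xc)\le\phi_{\beta}(x;\Xc)+16\theta.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar w$ be the minimizer in \eqref{eq:envelope}.
It does not depend on the samples.
Put $s:=-\nabla\phi(\bar w)$ and $\hat s:=-\nabla\hat\phi(\bar w)$, so that
\[
\hat s_e=\frac1r\sum_{i=1}^r\big(\xi_i^{\top}Q^{\top}L(\rho+\bar w)^{\dagger}a_e\big)^2.
\]
By Lemma~\ref{le:basic}(b), Lemma~\ref{le:gauss}, and a union bound, with the stated probability we have
\begin{equation}\label{eq:event}
\hat\phi(0)\le(1+\theta)\phi(0)\le2\qquad\text{and}\qquad|\hat s_e-s_e|\le\theta s_e\quad\text{for all }e.
\end{equation}
Assume \eqref{eq:event}.
Let $\Delta:=x^{+}-\bar w$ and $D:=\norms{\Delta}^2/(2\beta)$.
The optimality of $\bar w$ gives
\begin{equation}\label{eq:opt}
\iprods{s,\Delta}\le\tfrac1\beta\iprods{\bar w-x,\Delta}.
\end{equation}
By \eqref{eq:step}, the convexity of $\hat\phi$, and \eqref{eq:opt},
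\[
\theta\ge\hat F(x^{+})-\hat F(\bar w)\ge-\iprods{\hat s,\Delta}+\tfrac1\beta\iprods{\bar w-x,\Delta}+D\ge\iprods{s-\hat s,\Delta}+D.
\]
Since $x^+$ and $\bar w$ are nonnegative, $|\Delta_e|\le x^+_e+\bar w_e=\Delta_e+2\bar w_e$.
Hence \eqref{eq:event} yields
\[
D\le\theta+\theta\big(\iprods{s,\Delta}+2\iprods{s,\bar w}\big).
\]
Lemma~\ref{le:basic}(b) gives $\iprods{s,\bar w}\le1$.
Since $x\in\Xc$, we also have $\norms{\bar w-x}^2/(2\beta)\le\phi(x)\le1$, so \eqref{eq:opt} and Young's inequality give $\iprods{s,\Delta}\le1+D$.
Thus $D\le4\theta+\theta D$, and therefore $D\le8\theta$.

Finally, use $\bar w$ as a test point in the definition of $\phi_{\beta/2}(x^+;\Xc)$.
This gives $\phi_{\beta/2}(x^{+};\Xc)\le\phi(\bar w)+2D\le\phi_{\beta}(x;\Xc)+16\theta$.
\end{proof}

\noindent\textbf{The sampled homotopy.}
Algorithm~\ref{alg:A1} repeats the step with fresh samples and halves $\beta$ each time.
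The feasible set grows slightly at every iteration, which supplies the slack required in Lemma~\ref{le:step}.

\begin{algorithm}[ht!]
\caption{(Sampled smoothing homotopy)}\label{alg:A1}
\begin{algorithmic}[1]
\State \textbf{Input:} A polytope $\Xc$, the data $(\rho,Q)$ of \eqref{eq:phi}, and an accuracy $\omega\in(0,1)$.
\State \textbf{Initialization:} Set $x^0:=0$, $\beta_0:=2mU^2/\omega$, and $J:=\lceil\log_2(2\beta_0/(\omega\rho_{\min}^2))\rceil$.
\State Set $\theta:=\omega/(36J)$ and $r:=\lceil c_0\theta^{-2}\log N\rceil$, where $c_0$ is a large constant.
\State Set $\Xc_k:=(1-\theta)^{J-k}\Xc$ for $0\le k\le J$.
\For{$k:=0,1,\dots,J-1$}
\State Draw new vectors $\xi_1,\dots,\xi_r$, and form \eqref{eq:sampled} with $x:=x^k$ and $\beta:=\beta_k$.
\State Compute $x^{k+1}$ by the step \eqref{eq:step} over $\Xc_k$.
\State Set $\beta_{k+1}:=\beta_k/2$.
\EndFor
\State \textbf{Output:} $x^J$.
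\end{algorithmic}
\end{algorithm}

\subsection{Case 1: The trace criterion}
\begin{theorem}\label{th:trace}
Suppose that Assumption~\ref{as:A1} holds.
Let $\Xc=\alpha\Wc$ with $\alpha\in[1/2,1]$, and let $\rho\in\frac12\Xc$ have moderate entries.
Suppose that $\phi(0)\le1$ and $1/\omega\le\Lambda^{O(1)}$.
Then, with high probability:
\begin{itemize}
\item[$\mathrm{(a)}$] The last iterate of Algorithm~\ref{alg:A1} satisfies $x^J\in\Xc$ and $\phi(x^J)\le\min_{w\in\Xc}\phi(w)+\omega$.
\item[$\mathrm{(b)}$] The algorithm uses almost-linear time and $\Lambda^{O(1)}$ products of $Q$ with a vector.
\end{itemize}
\end{theorem}

\begin{proof}
We have $J=O(\log N)$ and $r,1/\theta\le\Lambda^{O(1)}$, and every $\beta_k$ is moderate.
Since $J\theta\le1/36$, each $\Xc_k$ contains $\frac12\Xc$,  and hence $\rho$.
Moreover, $x^0=0$ and $x^{k+1}\in\Xc_k=(1-\theta)\Xc_{k+1}$.
Lemmas~\ref{le:step} and~\ref{le:key} therefore apply at every iteration, conditionally on the past.
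A union bound over the iterations proves (b).

For (a), define the Lyapunov function
\[
\Vc_k:=\phi_{\beta_k}(x^k;\Xc_k).
\]
Since $\Xc_k\subset\Xc_{k+1}$, estimate \eqref{eq:key} gives $\Vc_{k+1}\le\Vc_k+16\theta$.
Let $w^{\star}$ minimize $\phi$ over $\Xc$, and note that $\norms{w^{\star}}^2\le mU^2$.
Testing $\Vc_0$ at $(1-\theta)^Jw^{\star}$ and using Lemma~\ref{le:basic}(a), we get
\[
\Vc_0\le(1-\theta)^{-J}\phi(w^{\star})+\frac{mU^2}{2\beta_0}\le\phi(w^{\star})+2J\theta+\frac\omega4.
\]
The choice of $J$ ensures $\beta_J\le\omega\rho_{\min}^2/2$, so Lemma~\ref{le:basic}(c) gives $\phi(x^J)\le\Vc_J+\omega/4$.
Altogether, $\phi(x^J)\le\phi(w^{\star})+18J\theta+\omega/2=\phi(w^{\star})+\omega$.
\end{proof}

\begin{remark}
Lemma~\ref{le:key} uses neither the graph structure nor the shape of $\Xc$.
Its proof works for arbitrary design vectors $a_e$, provided that the columns of $Q$ lie in their span.
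The Euclidean diameter of $\Xc$ and the Lipschitz constant of $\phi$ enter Algorithm~\ref{alg:A1} only through their logarithms.
The graph structure is needed to make the step \eqref{eq:step} fast.
\end{remark}

\subsection{Case 2: Schatten norms and the smallest eigenvalue}
For $w>0$ and an odd integer $p\ge1$, define
\[
M(w):=C^{\top}L(w)^{\dagger}C,\qquad\Psi(w):=\norms{M(w)}_p,\qquad\Psi^{\star}:=\inf\{\Psi(w):w\in\Wc,\ w>0\}.
\]
We have $\lambda(w)=1/\norms{M(w)}$, and $M(w)$ has rank at most $n$.
Hence
\begin{equation}\label{eq:compare}
\frac{1}{\lambda(w)}\le\Psi(w)\le\frac{n^{1/p}}{\lambda(w)}.
\end{equation}
Algorithm~\ref{alg:A2} minimizes $\Psi$ by conditional gradient steps.
It linearizes the Schatten norm but keeps the matrix inverse, so each direction is found by Algorithm~\ref{alg:A1}.

\begin{algorithm}[ht!]
\caption{(Spectral design)}\label{alg:A2}
\begin{algorithmic}[1]
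\State \textbf{Initialization:} Set $w^0:=\one/(mU)$, $\gamma:=\eps^3/(4p)$, $\delta:=\gamma\eps$, and $T:=\lceil\delta^{-1}\log(mU^2)\rceil$.
\For{$k:=0,1,\dots,T-1$}
\State\label{st:op} Construct $Z$ from (F3) for the weights $w^k$, and let $\tilde M:=C^{\top}ZC$.
\State\label{st:est} Compute $\hat\tau\in[\tau,2\tau]$, where $\tau:=\tr\tilde M^p$.
\State Let $Q:=\sqrt{\eps/\hat\tau}\;C\tilde M^{(p-1)/2}$ and $\rho:=\eps(w^k+w^0)$.
\State Let $z^k$ be the output of Algorithm~\ref{alg:A1} with $\Xc:=(1-2\eps)\Wc$ and $\omega:=\eps^2$.
\State Set $w^{k+1}:=(1-\gamma)w^k+\gamma(\rho+z^k)$.
\EndFor
\State \textbf{Output:} $w^T$ and $\hat\lambda:=\hat\tau^{-1/p}$, where $\hat\tau$ comes from Steps~\ref{st:op} and~\ref{st:est} applied to $w^T$.
\end{algorithmic}
\end{algorithm}

The matrices $\tilde M$ and $Q$ are only applied to vectors and are never formed.
In Step~\ref{st:est}, we take $3/2$ times the average of $\xi^{\top}\tilde M^p\xi$ over $O(\log N)$ Gaussian vectors $\xi$.
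By Lemma~\ref{le:gauss} with $\theta=1/3$, this lies in $[\tau,2\tau]$ with high probability.

\begin{theorem}\label{th:spectral}
Suppose that Assumption~\ref{as:A1} holds and that $p\le\Lambda^{O(1)}$ is odd.
With high probability, Algorithm~\ref{alg:A2} runs in almost-linear time, returns $w^T\in\Wc$, and has the following guarantees.
\begin{itemize}
\item[$\mathrm{(a)}$] $\Psi(w^T)\le(1+20\eps)\Psi^{\star}$.
\item[$\mathrm{(b)}$] If $p$ is the smallest odd integer with $p\ge\eps^{-1}\log(2n)$, then for \eqref{eq:main} we have
\[
(1-22\eps)\lambda^{\star}\le\hat\lambda\le\lambda(w^T).
\]
\item[$\mathrm{(c)}$] If $p=1$ and $C=I-\one\one^{\top}/n$, then $w^T$ minimizes the total effective resistance $n\tr L(w)^{\dagger}$ over $\Wc$ up to the factor $1+20\eps$.
\end{itemize}
\end{theorem}

\begin{proof}
The point $w^0$ belongs to $\Wc$.
Every $w\in\Wc$ satisfies $w\le mU^2w^0$, so $\Psi(w^0)\le mU^2\Psi^{\star}$.
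By induction, $w^k\in\Wc$ and $w^k\ge\eps w^0$, because $\rho+z^k$ has both properties.
Thus $w^k$ and $\rho$ have moderate entries, and $\rho\in2\eps\Wc\subset\frac12\Xc$.

Fix $k$.
We have $M(w^k)\preceq\tilde M\preceq(1+\delta)M(w^k)$.
Since $\rho\ge\eps w^k$, we also have
\begin{equation}\label{eq:width}
M(\rho+z)\preceq\eps^{-1}\tilde M\qquad\text{for all }z\ge0.
\end{equation}
The function passed to Algorithm~\ref{alg:A1} is $\phi(z)=(\eps/\hat\tau)\tr(\tilde M^{p-1}M(\rho+z))$.
By \eqref{eq:width}, $\phi(0)\le1$.
Hence Theorem~\ref{th:trace} applies, and the running time follows from $T,p\le\Lambda^{O(1)}$.

For any positive $w\in\Wc$, the point $z=(1-2\eps)w$ lies in $\Xc$ and satisfies $M(\rho+z)\preceq(1+4\eps)M(w)$.
Theorem~\ref{th:trace}(a), H\"older's inequality, and $\hat\tau\le2\tau$ therefore give
\[
\tr\big(\tilde M^{p-1}M(\rho+z^k)\big)\le(1+4\eps)\tau^{1-1/p}\Psi^{\star}+2\eps\tau.
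\]
Put $R_k:=\Psi^{\star}/\Psi(w^k)\le1$ and $D:=M(\rho+z^k)-\tilde M$.
Since $\tau^{1/p}\ge\Psi(w^k)$, the last bound and \eqref{eq:width} imply
\[
\tr(\tilde M^{p-1}D)\le(R_k-1+6\eps)\tau\qquad\text{and}\qquad\norms{D}_p\le2\eps^{-1}\tau^{1/p}.
\]
Let $h(t):=\tr(\tilde M+tD)^p$.
For $p\ge3$ and $t\in[0,\gamma]$, H\"older's inequality gives
\[
h''(t)\le p(p-1)\norms{\tilde M+tD}_p^{p-2}\norms{D}_p^2\le4p^2\eps^{-2}(1+2\gamma/\eps)^p\,\tau\le8p^2\eps^{-2}\tau.
\]
For $p=1$, we have $h''=0$.
The convexity of $M$ gives $M(w^{k+1})\preceq\tilde M+\gamma D$, so
\[
\Psi(w^{k+1})^p\le h(\gamma)\le\tau\big[1+p\gamma(R_k-1+6\eps)+4p^2\gamma^2\eps^{-2}\big]=\tau\big[1+p\gamma(R_k-1+7\eps)\big].
\]
Using $\tau^{1/p}\le(1+\gamma\eps)\Psi(w^k)$, we conclude that
\[
\Psi(w^{k+1})\le\Psi(w^k)\exp\big(\gamma(R_k-1+8\eps)\big).
\]
If $R_k\le1-9\eps$, then $\Psi$ is multiplied by at most $e^{-\delta}$.
Otherwise, $\Psi(w^{k+1})\le e^{8\delta}\Psi^{\star}/(1-9\eps)$.
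By induction,
\[
\Psi(w^k)\le\Psi^{\star}\max\Big\{mU^2e^{-k\delta},\ \frac{e^{8\delta}}{1-9\eps}\Big\}.
\]
Taking $k=T$ proves (a), and (c) is a special case.

For (b), mixing an optimal solution of \eqref{eq:main} with a small multiple of $w^0$ shows that $\lambda^{\star}$ is the supremum of $\lambda(w)$ over positive $w\in\Wc$.
Hence $\Psi^{\star}\le n^{1/p}/\lambda^{\star}$ by \eqref{eq:compare}.
It follows that
\[
\frac1{\lambda(w^T)}\le\Psi(w^T)\le\frac1{\hat\lambda}\le2^{1/p}(1+\delta)\Psi(w^T)\le\frac{(2n)^{1/p}(1+\delta)(1+20\eps)}{\lambda^{\star}}\le\frac{e^{22\eps}}{\lambda^{\star}}.\qedhere
\]
\end{proof}

\subsection{Case 3: The fastest mixing Markov chain}
Let $\pi>0$ be a probability distribution on $V$, and put $\Pi:=\mathrm{Diag}(\pi)$.
A chain on $G$ may move along an edge or stay at its current vertex.
Its \emph{spectral gap} is one minus its second largest eigenvalue.
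Its \emph{absolute gap} is one minus the largest modulus of its eigenvalues on the $\pi$-mean-zero functions.
Let $\lambda^{\star}$ be the largest spectral gap of a $\pi$-reversible chain on $G$.

\begin{theorem}\label{th:fmmc}
Let $G$ be connected and $\eps\in(0,1)$.
In time $m^{1+o(1)}(\eps^{-1}\log(1/\pi_{\min}))^{O(1)}$, one can compute with high probability:
\begin{itemize}
\item[$\mathrm{(a)}$] a $\pi$-reversible chain on $G$ with spectral gap at least $(1-\eps)\lambda^{\star}$, and a number $\hat\lambda\in[(1-\eps)\lambda^{\star},\lambda^{\star}]$;
\item[$\mathrm{(b)}$] a $\pi$-reversible chain on $G$ with absolute gap at least $(1-\eps)\lambda^{\star}/(1+\lambda^{\star}/2)$.
\end{itemize}
\end{theorem}

\begin{proof}
The $\pi$-reversible chains on $G$ are the matrices $I-\Pi^{-1}L(w)$ with $w\ge0$ and $\sum_{e\ni v}w_e\le\pi_v$ for all $v$.
The spectral gap of such a chain is $\lambda(w)$ for $C:=\Pi^{1/2}-\pi\sqrt{\pi}^{\top}$, because $CC^{\top}=\Pi-\pi\pi^{\top}$.
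Take $b:=\pi$, $u:=\one$, $\ell:=\one$, and $U:=1/\pi_{\min}$.
The last two families of constraints in \eqref{eq:polytope} are then redundant, and Assumption~\ref{as:A1} holds.
Theorem~\ref{th:spectral}(b) with accuracy $\eps/30$ proves (a).

For the computed weights, the nonzero eigenvalues of $\Pi^{-1}L(w)$ lie in $[\hat\lambda,2]$.
The weights $2w/(2+\hat\lambda)$ therefore give a chain whose nontrivial eigenvalues have modulus at most $(2-\hat\lambda)/(2+\hat\lambda)$.
Its absolute gap is at least $\hat\lambda/(1+\hat\lambda/2)$, which proves (b).
\end{proof}

\begin{remark}
The objective in \cite{BDX04} is the absolute gap, whose optimal value is at most $\lambda^{\star}\le2$.
Part (b) is thus always within a factor $2/(1-\eps)$ of that optimum.
It has relative error $O(\eps)$ when $\lambda^{\star}\le\eps$, which is the regime in which a factor $1/\lambda^{\star}$ in the running time matters.
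\end{remark}

\section{Concluding Remarks}\label{sec:concl}
We have shown that the fastest mixing Markov chain, and more generally the design problem \eqref{eq:main}, can be approximated in almost-linear time with no dependence on the optimal eigenvalue.
The smoothing homotopy reduces the matrix objective to problems with a few demand vectors, and minimum-cost flows solve those problems.

The result has three limitations.
First, the dependence on $1/\eps$ is polynomial with a large exponent, which we have not optimized.
Second, the algorithm returns the weights and the approximate optimal value, but not a dual embedding of the vertices.
Third, it relies on (F1) and is at present a complexity result; we report no numerical experiments.
We also leave open whether a similar bound holds for the Eulerian reweightings of directed graphs considered in \cite{LTW24}.

\appendix

\section{Appendix 1: Technical Lemmas}\label{apdx:tech}
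The first lemma is a standard concentration bound.

\begin{lemma}\label{le:gauss}
Let $H\succeq0$, let $\theta\in(0,1)$, and let $\xi_1,\dots,\xi_r$ be independent standard Gaussian vectors.
With probability at least $1-2e^{-r\theta^2/8}$, we have $\big|\frac1r\sum_i\xi_i^{\top}H\xi_i-\tr H\big|\le\theta\tr H$.
\end{lemma}

\begin{proof}
We may assume that $\tr H=1$.
Then $\xi_i^{\top}H\xi_i$ is a convex combination of $\chi^2_1$ variables.
By Jensen's inequality, $\mathbb{E}e^{t(\xi_i^{\top}H\xi_i-1)}\le\mathbb{E}e^{t(\chi_1^2-1)}\le e^{2t^2}$ for $|t|\le1/4$.
Apply Chernoff's bound with $t=\pm\theta/4$.
\end{proof}

The second lemma relates the local constraints in \eqref{eq:polytope} to a congestion measure for flows.
For $f\in\R^m$, define
\[
F_v(f):=\sum_{e\ni v}|f_e|,\qquad\Omega(f):=\sum_{v\in V}\frac{F_v(f)^2}{b_v}+\sum_{e\in E}\frac{f_e^2}{u_e}.
\]
Here and below, $0/0:=0$.

\begin{lemma}\label{le:congestion}
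The following statements hold for every $f\in\R^m$.
\begin{itemize}
\item[$\mathrm{(a)}$] If $z\in\alpha\Wc$ and $z>0$, then $\Omega(f)\le3\alpha\sum_ef_e^2/z_e$.
\item[$\mathrm{(b)}$] The weights $\nu_e(f):=\min\{u_e,\ \min_{v\in e}b_v|f_e|/F_v(f)\}$ satisfy the degree and capacity constraints in \eqref{eq:polytope}, and $\sum_ef_e^2/\nu_e(f)\le\Omega(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives $F_v(f)^2\le\alpha b_v\sum_{e\ni v}f_e^2/z_e$, and we have $1/u_e\le\alpha/z_e$.
Every edge has two endpoints, so (a) follows.
In (b), the constraints hold by construction.
For the last claim, sum the inequality $f_e^2/\nu_e(f)\le f_e^2/u_e+\sum_{v\in e}|f_e|F_v(f)/b_v$ over $e$.
\end{proof}

The third lemma concerns convex flows in a digraph.
A flow $f\ge0$ is feasible for a supply vector $d$ if outflow minus inflow equals $d$ at every node.
For arc costs $h_a$ and node potentials $\varphi$, the \emph{dual value} is
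\[
d^{\top}\varphi-\sum_ah_a^{*}\big(\varphi_{\mathrm{tail}(a)}-\varphi_{\mathrm{head}(a)}\big),\qquad h_a^{*}(\sigma):=\sup_{t\ge0}\{\sigma t-h_a(t)\}.
\]
By Fenchel's inequality, it is at most the cost $\sum_ah_a(f_a)$ of any feasible flow.

\begin{lemma}\label{le:flow}
Consider a strongly connected digraph with $O(m)$ arcs and costs $h_a(t)=\alpha_at+\gamma_at^{q_a}$, where $q_a\in\{4/3,2\}$, $0\le\alpha_a\le N^{O(1)}$, and $\gamma_a$ is moderate.
Suppose that $\one^{\top}d=0$, $\norms{d}_1\le N^{O(1)}$, and the minimum cost is at most $3$.
If $\zeta\in(0,1)$ and $1/\zeta\le\Lambda^{O(1)}$, then with high probability one can compute, in almost-linear time, a feasible flow and potentials whose cost and dual value differ by at most $\zeta$.
\end{lemma}

\begin{proof}
Let $S:=\norms{d}_1+1$, and let $\delta$ be a sufficiently small inverse power of $N$.
We write $\mathsf e$ for any quantity bounded by $N^{O(1)}\delta^{1/3}$, with an exponent that does not depend on $\delta$.
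Round $d$ to a vector $d'$ of multiples of $\delta$ with $\one^{\top}d'=0$ and $\norms{d-d'}_1=O(m\delta)\le1$.
Either of $\pm(d-d')$ can be routed in linear time along an in-tree and an out-tree with a common root.
Adding such a routing to a flow with entries at most $S$ changes its cost by $\mathsf e$.

Put $t_0:=0$, and let $t_{j+1}$ be the smallest multiple of $\delta$ exceeding $(1+\zeta/8)t_j$.
Stop at the first index $I$ with $t_I\ge S$, so that $I=O(\zeta^{-1}\log N)$, and set $t_{I+1}:=\infty$.
Let $\underline h_a$ vanish at $0$ and have slope $\delta\lfloor h_a'(t_j)/\delta\rfloor$ on $[t_j,t_{j+1})$.
This function is convex, and $\underline h_a\le h_a$.
For $j<I$ and $t\in[t_j,t_{j+1}]$, we have $t\le(1+\zeta/8)t_j+\delta$.
Since $q_a-1\in\{1/3,1\}$, this gives $h_a'(t)\le(1+\zeta/8)h_a'(t_j)+\mathsf e$.
Hence
\begin{equation}\label{eq:pl}
h_a(t)\le(1+\zeta/8)\underline h_a(t)+\mathsf e\qquad\text{for }t\in[0,S].
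\end{equation}

Represent each linear piece by a parallel arc, giving the last one capacity $t_I$.
After scaling, (F1) computes an optimal flow $f'$ for the costs $\underline h_a$ and supplies $d'$.
No arc has $f'_a>S$.
Indeed, such an arc would lie on a directed cycle in the support of $f'$ and have positive marginal cost, so reducing the flow on that cycle would lower the cost.
The artificial capacities are therefore inactive.

Apply (F2) to the residual graph, and let $\varphi$ be minus the distances from a root.
Then $\norms{\varphi}_{\infty}\le N^{O(1)}$, independently of $\delta$.
The potential drop along each arc $a$ is a subgradient at $f'_a$ of $\underline h_a$ restricted to $[0,\infty)$.
Consequently, $\sum_a\underline h_a(f'_a)$ equals the dual value of $\varphi$ for the data $(\underline h,d')$.
Since $\underline h_a^{*}\ge h_a^{*}$ and $|(d-d')^{\top}\varphi|\le\mathsf e$, the dual value of $\varphi$ for $(h,d)$ is at least $\sum_a\underline h_a(f'_a)-\mathsf e$.

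An optimal flow for $(h,d)$ is acyclic, so its entries are at most $S$.
Adding a routing of $d'-d$ to it shows that $\sum_a\underline h_a(f'_a)\le3+\mathsf e$.
Finally, add a routing of $d-d'$ to $f'$.
By \eqref{eq:pl}, the resulting flow and $\varphi$ have duality gap at most $3\zeta/8+\mathsf e\le\zeta$.
\end{proof}

\section{Appendix 2: Technical Proof of Lemma~\ref{le:step}}\label{apdx:step}
After rescaling $b$, $u$, and $\ell$, we may assume that $\Xc=\Wc$.
Write $\Wc=\{w\ge0:Kw\le\one\}$, where $K\ge0$ has one row for each of the $n+m+1$ constraints in \eqref{eq:polytope}.
Put $\psi(w):=\norms{w-x}^2/(2\beta)$, and let $w^{\circ}$ minimize $\hat F=\hat\phi+\psi$ over $\Wc$.
Then
\[
\psi(w^{\circ})\le\hat F^{\star}:=\hat F(w^{\circ})\le\hat F(x)\le2.
\]
Set
\[
\zeta:=\theta^2/18,\qquad\Gamma:=24r/\zeta^2,\qquad\varpi:=1+r\Gamma^2.
\]
The quantities $1/\zeta$, $\Gamma$, and $\varpi$ are all at most $\Lambda^{O(1)}$.

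\subsection{An oracle of bounded width}
We first solve the problem with the constraints aggregated into a single one, while keeping the violation of each original constraint bounded.

\begin{lemma}\label{le:oracle}
For any probability vector $y$ on the rows of $K$, one can compute, in almost-linear time and with high probability, a vector $w'\ge0$ such that
\[
\hat F(w')\le\hat F^{\star}+6\zeta,\qquad y^{\top}Kw'\le1+3\zeta,\qquad Kw'\le\varpi\one.
\]
\end{lemma}

\begin{proof}
Let $c:=(1-\zeta)K^{\top}y+\zeta\ell$ and $\Dc:=\{w\ge0:c^{\top}w\le1\}$.
The entries of $c$ are moderate, and $\Wc\subset\Dc$.

\medskip
\noindent\textit{Step 1: An auxiliary network.}
For $w\in\Dc$, construct the following strongly connected digraph.
Each $v\in V$ gives two nodes $v^-$ and $v^+$, joined by a \emph{vertex arc} $v^-\to v^+$ of cost $t^2/(\Gamma b_v)$.
Each of the two orientations $\vec e=(v,v')$ of an edge $e$ gives a new node $o_{\vec e}$ and three arcs:
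\begin{itemize}
\item a \emph{capacity arc} $v^+\to o_{\vec e}$ of cost $t^2/(\Gamma u_e)$;
\item a \emph{main arc} $o_{\vec e}\to v'^{-}$ of cost $t^2/(\rho_e+w_e)$;
\item a parallel \emph{repair arc} $o_{\vec e}\to v'^{-}$ of cost $\Gamma\big(\sqrt{c_e}\,t+\beta^{-1/3}t^{4/3}\big)$.
\end{itemize}
For commodity $i$, place the supply $(g_i)_v$ at $v^-$ if it is positive, and at $v^+$ otherwise.
The supplies are polynomially bounded, since $\norms{g_i}^2\le\hat\phi(0)\norms{L(\rho)}$.
For feasible flows $\mathbf f$ and potentials $\boldsymbol\varphi$, one of each per commodity, let $\Pc(\mathbf f,w)$ be the total cost and $\Hc(\boldsymbol\varphi,w)$ the total dual value.
The function $\Pc$ is jointly convex.

Any flow $f$ routing $g_i$ in $G$ can be sent through the network without using repair arcs.
The vertex arc of $v$ then carries at most $F_v(f)$, so the cost is at most $\sum_ef_e^2/(\rho_e+w_e)+\Omega(f)/\Gamma$.
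Apply this to the electrical flows for $\rho\in\Wc$ and for $\rho+w^{\circ}\in2\Wc$.
Lemma~\ref{le:congestion}(a) gives
\begin{equation}\label{eq:net}
\min_{\mathbf f\text{ without repair arcs}}\Pc(\mathbf f,w)\le2+\frac6\Gamma\le3,
\qquad
\min_{\mathbf f}\Pc(\mathbf f,w^{\circ})\le\hat\phi(w^{\circ})+\frac{12}\Gamma.
\end{equation}
Applying Lemma~\ref{le:flow} to each commodity with accuracy $\zeta/r$, we obtain $(\mathbf f,\boldsymbol\varphi)$ with
\begin{equation}\label{eq:gap}
\Pc(\mathbf f,w)\le\Hc(\boldsymbol\varphi,w)+\zeta.
\end{equation}

\medskip
\noindent\textit{Step 2: Bounded subgradients.}
Let $\sigma_{i,\vec e}$ be the positive part of the potential drop of commodity $i$ along the main arc of $\vec e$.
Only the main arcs depend on $w$, and their conjugate costs equal $(\rho_e+w_e)\sigma_{i,\vec e}^2/4$.
Therefore
\begin{equation}\label{eq:affine}
\Hc(\boldsymbol\varphi,w)=\Hc(\boldsymbol\varphi,w^{\circ})+\iprods{s,w^{\circ}-w},\qquad s_e:=\frac14\sum_{i,\vec e}\sigma_{i,\vec e}^2,
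\end{equation}
where the sum defining $s_e$ runs over all commodities and both orientations of $e$.

Put $z_{i,\vec e}:=\max\{\sigma_{i,\vec e}-\Gamma\sqrt{c_e},0\}$.
The conjugate cost of the corresponding repair arc is $\frac{27}{256}\beta\Gamma^{-3}z_{i,\vec e}^4$.
Weak duality in the network without repair arcs, together with \eqref{eq:net}, shows that $\Hc(\boldsymbol\varphi,w)$ plus the sum of these conjugate costs is at most $3$.
By \eqref{eq:gap}, $\Hc(\boldsymbol\varphi,w)\ge-1$.
Hence the sum of all $z_{i,\vec e}^4$ is at most $38\Gamma^3/\beta$.
It follows that
\[
0\le s_e\le r\Gamma^2c_e+s'_e,\qquad s'_e:=\frac12\sum_{i,\vec e}z_{i,\vec e}^2,\qquad\norms{s'}^2\le\frac{19r\Gamma^3}{\beta}.
\]
Define a norm by $\norms{\Delta}_{\bullet}^2:=(\sum_ec_e|\Delta_e|)^2+\norms{\Delta}^2/\beta$.
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lip}
|\iprods{s,\Delta}|\le B\norms{\Delta}_{\bullet}\quad\text{for all }\Delta\in\R^m,\qquad B:=2r\Gamma^2.
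\end{equation}

\medskip
\noindent\textit{Step 3: Dual averaging.}
Let $\Rc(w):=\sum_ec_ew_e\log(c_ew_e)+\psi(w)$.
On $\Dc$, this function is $1$-strongly convex for $\norms{\cdot}_{\bullet}$, and its first term lies in $[-1-\log m,0]$.
Set $\eta:=\zeta/B^2$ and $T_1:=\lceil2(6+\log m)B^2/\zeta^2\rceil$.
For $j\ge1$, let $w^j$ minimize
\[
H_j(w):=\eta^{-1}\Rc(w)+j\psi(w)-\sum_{l<j}\iprods{s^l,w}
\]
over $\Dc$, and obtain $(\mathbf f^j,\boldsymbol\varphi^j,s^j)$ from Steps 1 and 2 at $w=w^j$.
Strong convexity and \eqref{eq:lip} give
\[
H_{j+1}(w^{j+1})\ge H_j(w^j)+\psi(w^{j+1})-\iprods{s^j,w^j}-\eta B^2/2.
\]
Sum this over $j\le T_1$.
Use $H_1(w^1)\ge\psi(w^1)-(1+\log m)/\eta$, the bound $H_{T_1+1}(w^{T_1+1})\le H_{T_1+1}(w^{\circ})$, and $\psi(w^{\circ})\le2$.
The result is
\begin{equation}\label{eq:regret}
\sum_{j=1}^{T_1}\big[\psi(w^j)-\psi(w^{\circ})+\iprods{s^j,w^{\circ}-w^j}\big]\le\frac{3+\log m}{\eta}+2+\frac{\eta B^2T_1}{2}\le\zeta T_1-1.
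\end{equation}

The minimizers need not be computed exactly.
Once the multiplier of $c^{\top}w\le1$ is fixed, minimizing $H_j$ splits into $m$ strongly convex scalar problems.
Nested bisection therefore finds a point of $\Dc$ within any distance $N^{-O(1)}$ of the minimizer in time $m\log^{O(1)}N$.
Inequality \eqref{eq:regret} holds for every sequence $(s^j)$ satisfying \eqref{eq:lip}, and both $\norms{s^j}$ and the Lipschitz constant of $\psi$ on $\Dc$ are at most $N^{O(1)}$.
So we may use the computed points as the $w^j$, and the left-hand side of \eqref{eq:regret} is still at most $\zeta T_1$.

Let $(\bar{\mathbf f},\bar w)$ be the average of the pairs $(\mathbf f^j,w^j)$ for $j\le T_1$.
By \eqref{eq:gap}, \eqref{eq:affine}, weak duality, and \eqref{eq:net},
\[
\Pc(\mathbf f^j,w^j)\le\hat\phi(w^{\circ})+12/\Gamma+\iprods{s^j,w^{\circ}-w^j}+\zeta.
\]
Averaging over $j$, and using joint convexity and the regret bound, we obtain
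\begin{equation}\label{eq:avg}
\Pc(\bar{\mathbf f},\bar w)+\psi(\bar w)\le\hat F^{\star}+3\zeta\le3.
\end{equation}

\medskip
\noindent\textit{Step 4: Repair and truncation.}
Let $h_e$ be the total flow of $\bar{\mathbf f}$ on the repair arcs of $e$, summed over commodities and orientations.
This sum has $2r$ terms, so \eqref{eq:avg} gives
\[
\Xi:=\sum_e\big(\sqrt{c_e}\,h_e+\beta^{-1/3}h_e^{4/3}\big)\le\frac{3(2r)^{1/3}}{\Gamma}\le\frac{\zeta^2}{4}.
\]
The additional weights $d_e:=\min\{h_e/\sqrt{c_e},\ \beta^{1/3}h_e^{2/3}\}$ satisfy
\begin{equation}\label{eq:repair}
\sum_e\frac{h_e^2}{d_e}\le\Xi,\qquad c^{\top}d\le\Xi,\qquad\frac{\norms{d}^2}{\beta}\le\Xi.
\end{equation}

Let $\bar f_i\in\R^m$ be the net flow of commodity $i$ along the edges of $G$, counting both main and repair arcs.
It routes $g_i$.
The quantity $F_v(\bar f_i)$ is at most twice the flow on the vertex arc of $v$, and $|\bar f_{i,e}|$ is at most the larger of the flows on the two capacity arcs of $e$.
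Hence $\sum_i\Omega(\bar f_i)\le4\Gamma\,\Pc(\bar{\mathbf f},\bar w)\le12\Gamma$.
With $\nu$ from Lemma~\ref{le:congestion}(b), the output is the entrywise minimum
\[
w':=\min\Big\{\bar w+d,\ \ x+\Gamma^2\sum_{i=1}^r\nu(\bar f_i)\Big\}.
\]

We first bound the objective.
For nonnegative $t$ and $t'$, we have
\[
\frac{(t+t')^2}{\rho_e+\bar w_e+d_e}\le\frac{t^2}{\rho_e+\bar w_e}+\frac{t'^2}{d_e}.
\]
Apply this to the main and repair flows of each commodity and orientation.
With \eqref{eq:thomson}, \eqref{eq:repair}, and Lemma~\ref{le:congestion}(b), it gives
\[
\hat\phi(w')\le\sum_{i,e}\Big(\frac{\bar f_{i,e}^2}{\rho_e+\bar w_e+d_e}+\frac{\bar f_{i,e}^2}{\Gamma^2\nu_e(\bar f_i)}\Big)\le\Pc(\bar{\mathbf f},\bar w)+\Xi+\frac{12}{\Gamma}\le\Pc(\bar{\mathbf f},\bar w)+\zeta.
\]
If a coordinate is truncated, then $x_e\le w'_e\le\bar w_e+d_e$.
Therefore
\[
\psi(w')\le\psi(\bar w+d)\le\psi(\bar w)+\sqrt{2\psi(\bar w)\Xi}+\Xi/2\le\psi(\bar w)+2\zeta.
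\]
Together with \eqref{eq:avg}, these bounds prove $\hat F(w')\le\hat F^{\star}+6\zeta$.

It remains to check the constraints.
We have $c^{\top}w'\le c^{\top}(\bar w+d)\le1+\zeta$.
By the definition of $c$, this implies $y^{\top}Kw'\le(1+\zeta)/(1-\zeta)\le1+3\zeta$ and $\ell^{\top}w'\le2/\zeta\le\varpi$.
For the degree and capacity rows, $x\in\Wc$ and Lemma~\ref{le:congestion}(b) bound the corresponding entry of $Kw'$ by $1+r\Gamma^2=\varpi$.
The computation consists of $rT_1\le\Lambda^{O(1)}$ calls to Lemma~\ref{le:flow} and $m\Lambda^{O(1)}$ further operations.
\end{proof}

\subsection{The proof of Lemma~\ref{le:step}: Enforcing all constraints}
\begin{proof}
Set $T_2:=\lceil\varpi\zeta^{-2}\log(n+m+1)\rceil$.
For $j=1,\dots,T_2$, let $y^j$ be the probability vector proportional to the entrywise exponential of $(\zeta/\varpi)\sum_{l<j}Kw^l$.
Let $w^j$ be the output of Lemma~\ref{le:oracle} for $y^j$.

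For $t\in[0,\zeta]$, we have $e^t\le1+(1+\zeta)t$.
Hence the logarithm of the normalizing constant of $y^j$ increases by at most $(\zeta/\varpi)(1+\zeta)(1+3\zeta)$ in each iteration.
It starts at $\log(n+m+1)$, and it dominates every exponent.
The average $\tilde w$ of the vectors $w^j$ thus satisfies
\[
K\tilde w\le\big[\zeta+(1+\zeta)(1+3\zeta)\big]\one\le(1+6\zeta)\one.
\]
By convexity, it also satisfies $\hat F(\tilde w)\le\hat F^{\star}+6\zeta$.

Finally, put $x^{+}:=(1-\theta/3)\tilde w+(\theta/3)x$.
Since $Kx\le(1-\theta)\one$ and $6\zeta=\theta^2/3$, we get $Kx^{+}\le\one$.
Since $\hat F\ge0$ and $\hat F(x)\le2$, we also get
\[
\hat F(x^{+})\le\hat F^{\star}+\theta^2/3+2\theta/3\le\hat F^{\star}+\theta.
\]
This is \eqref{eq:step}.
The procedure makes $T_2\le\Lambda^{O(1)}$ calls to Lemma~\ref{le:oracle}, so it runs in almost-linear time.
\end{proof}

\end{document}
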